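\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\co{\colon\thinspace}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\sys{{\rm Sys}}
\newcommand\stsys{{\rm Stsys}}
\newcommand\vol{{\rm Vol}}
\newcommand\volm{{\rm Vol}_{\rm m}}
\newcommand\volht{{\rm Vol}_{\rm HT}}
\newcommand\volbh{{\rm Vol}_{\rm BH}}
\newcommand\volj{{\rm Vol}_{\rm J}}
\newcommand\tr{{\rm tr}}
\newcommand\st{{\rm st}}
\newcommand{\cf}{{\it cf.}}

\begin{document}

\title[Relative stable systoles of Finsler complexes]
{Relative stable systoles of relative-essential Finsler complexes}
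\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let~$X$ be a Finsler~$n$--complex which is essential with respect to a
homomorphism~$\phi \co \pi_1(X) \to \Z^n$.  We show that its relative
stable systole is at most~$C \sqrt{n}\, \log(n+1) \, \vol(X)^{1/n}$,
for both the Holmes--Thompson and the Hausdorff volume.  Comparison
with a Riemannian metric gives a constant of order~$n$, and the
exponent~$\frac12$ is optimal.  The logarithm disappears if the tangent
norms are uniformly~$K$--convex.  The inequality follows from a sharp
volume comparison between~$X$ and the flat torus defined by its stable
norm, for a notion of volume based on mean width.  The same comparison
answers the volume growth and filling problems of Burago and Ivanov in
every dimension, up to a factor of~$(C \log(n+1))^n$.
\end{abstract}

\maketitle

\tableofcontents

\section{Relative stable systoles}

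Minkowski's theorem bounds the systole of a flat Finsler~$n$--torus
by~$\sqrt{n}$ times the~$n$th root of its Hausdorff volume, whatever
the norm.  We extend this bound, at the cost of a logarithm, to the
stable systole of arbitrary Finsler tori.  We work in the setting of
relative-essential complexes, as Katz, Katz, Sabourau, Shnider and
Weinberger~\cite{KKSSW} do in dimension two.

Let~$X$ be a finite connected simplicial~$n$--complex, and
let~$\phi \co \pi_1(X) \to \Z^n$ be a homomorphism.  A {\em piecewise
Finsler metric\/} on~$X$ is a continuous field of norms on each closed
simplex, these fields agreeing on common faces.  It defines a length
metric~$d$ on~$X$ and on its covers.

\begin{definition}
We say that~$X$ is~$\phi$--{\em essential\/} if no map~$X \to T^n$
inducing~$\phi$ takes its values in the~$(n-1)$--skeleton of the torus.
\end{definition}

The basic examples are the torus itself and the closed manifolds
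mapping to it with nonzero degree.  If~$X$ is~$\phi$--essential, the
image~$\Lambda$ of~$\phi$ has rank~$n$, since otherwise~$\phi$ would be
induced by a map to a torus of smaller dimension.
Set~$V=\Lambda \otimes \R$, and let~$\overline{X}$ be the cover of~$X$
with deck group~$\Lambda$.

\begin{definition}
The {\em stable norm\/} is the norm on~$V$ determined by
\[
\|\gamma\|_{\st} = \lim_{k \to \infty} \tfrac{1}{k}\,
d\bigl(x,(k\gamma) \cdot x\bigr),
\qquad \gamma \in \Lambda,\ x \in \overline{X},
\]
\cf~\cite[\S 8.5]{BBI}.  The {\em relative stable
systole\/}~$\stsys(X,\phi)$ is the least stable norm of a nonzero
element of~$\Lambda$.  The {\em stable torus\/}~$T(X,\phi)$ is the flat
Finsler torus~$(V,\|\cdot\|_{\st})/\Lambda$.
\end{definition}

We write~$\omega_n$ for the volume of the Euclidean unit
ball~$B^n \subset \R^n$.  Consider a norm on~$\R^n$ with unit ball~$B$
and dual unit ball~$B^*$.  Its {\em Busemann--Hausdorff
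volume\/}~$\volbh$ and its {\em Holmes--Thompson volume\/}~$\volht$
are the multiples of the Lebesgue measure~$|\cdot|$ with
densities~$\omega_n/|B|$ and~$|B^*|/\omega_n$, respectively.  The
volume of a complex is obtained by integrating over its~$n$--simplices,
each counted once.

\begin{theorem}
\label{theo:main}
There is a universal constant~$C$ such that
every~$\phi$--essential piecewise Finsler~$n$--complex~$X$ satisfies
\begin{equation}
\label{eq:main}
\stsys(X,\phi) \leq C \sqrt{n} \, \log(n+1) \; \volht(X)^{1/n}.
\end{equation}
The same inequality holds for~$\volbh$.
\end{theorem}

By the Minkowski--Hlawka theorem, some flat Riemannian tori of unit
volume have systole at least~$\omega_n^{-1/n} \geq \sqrt{n/2\pi e}$.
Hence the best constant in~\eqref{eq:main} is~$n^{1/2+o(1)}$.
Proposition~\ref{prop:K} gives a more precise statement, which involves
all the successive minima and replaces the logarithm by
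the~$K$--convexity constant of the tangent norms.

We deduce Theorem~\ref{theo:main} from a sharp inequality for a third
notion of volume.  Let~$\sigma$ be the uniform probability measure on
the unit sphere~$S \subset \R^n$.

\begin{definition}
\label{def:mean}
Let~$E$ be a normed space of dimension~$n$.  For a linear
map~$A \co \R^n \to E$, set
\[
M(A) = \int_S \|Au\| \, d\sigma(u).
\]
A {\em mean frame\/} of~$E$ is a map~$A$ which maximizes the volume of
the ellipsoid~$A(B^n)$ under the constraint~$M(A) \leq 1$.  The {\em
mean volume\/}~$\volm$ is the Haar measure of~$E$ for which this
ellipsoid has volume~$\omega_n$.
\end{definition}

All three volumes agree with the usual one for Riemannian metrics.

\begin{theorem}
\label{theo:comp}
Every~$\phi$--essential piecewise Finsler~$n$--complex~$X$ satisfies
\[
\volm(X) \geq \volm(T(X,\phi)).
\]
Equality holds for every flat Finsler torus, with~$\phi$ an
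isomorphism.
\end{theorem}

The comparison gives the following lower bound for the volume of large
balls.  It is a large-scale counterpart of the GG-property
of~\cite{KKSSW}.

\begin{corollary}
\label{coro:ball}
If~$X$ is~$\phi$--essential, the balls of~$\overline{X}$ satisfy
\[
\liminf_{r \to \infty} \frac{\volm \, B(x,r)}{\omega_n r^n} \geq 1,
\qquad
\liminf_{r \to \infty} \frac{\volht \, B(x,r)}{\omega_n r^n} \geq
\frac{1}{(C \log (n+1))^{n}}.
\]
The first bound is sharp, and the second also holds for~$\volbh$.
\end{corollary}

Our method applies to fillings as well.

\begin{theorem}
\label{theo:fill}
Let~$D$ be a compact domain with smooth boundary in an
$n$--dimensional normed space.  Let~$W$ be a compact connected
Finsler~$n$--manifold with~$\partial W = \partial D$, such
that~$d_W(x,y) \geq \|x-y\|$ for all~$x,y \in \partial D$.  Then
\[
\volm(W) \geq \volm(D)
\qquad \text{and} \qquad
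\volht(W) \geq \frac{\volbh(D)}{(C \log(n+1))^{n}}.
\]
\end{theorem}

These results fall short of the statement one would like to have,
namely a bound of order~$\sqrt{n}$ for the {\em relative
systole\/}~$\sys(X,\phi)$, the least length of a loop outside the
kernel of~$\phi$, with an arbitrary group in place of~$\Z^n$.  We
control the relative systole only asymptotically along finite covers,
\cf~Corollary~\ref{coro:cover}.  We also do not decide whether the
logarithm in~\eqref{eq:main} is necessary.

The next section places the results among earlier ones.  The proofs
occupy Sections~\ref{sec:mean} to~\ref{sec:ball}.

\section{Earlier work on the volume of tori}

M.~Gromov~\cite{Gr83} proved a systolic inequality for all essential
Riemannian polyhedra.  A.~Nabutovsky~\cite{Na}, building on an argument
of P.~Papasoglu~\cite{Pa}, showed that its constant grows at most
linearly with the dimension.

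More is known for the stable systole of a Riemannian torus.
D.~Burago and S.~Ivanov~\cite{BI95} proved that large balls in the
universal cover have asymptotically at least the Euclidean volume.
Their argument yields Gromov's sharp stable systolic inequality, whose
constant is the square root of the Hermite constant and so has
order~$\sqrt{n}$; see~\cite[Chapter~4]{Gr99} and~\cite{IK}.

Burago and Ivanov~\cite{BI02} asked whether flat metrics also minimize
the volume growth among Finsler tori.  They related this question to
the problem, going back to H.~Busemann, of whether flat regions in
normed spaces minimize volume.  They settled the two-dimensional case
for the Holmes--Thompson volume in~\cite{BI02}, and for the Hausdorff
volume in~\cite{BI12}.  For sharp systolic inequalities on Finsler and
metric two-tori, see \cite{Sa, ABT, IMV}.  Flat Finsler tori of any
dimension are studied in~\cite{ABT}.

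In higher dimensions, the available sharp comparison concerns the {\em
inscribed Riemannian volume\/}~$\volj$, normalized by the John
ellipsoid of the unit ball; see Ivanov~\cite{Iv}.  When the unit ball is
a cube, the ratios~$\volj/\volht$ and~$\volj/\volbh$ are both
$n^{n/2} e^{O(n)}$.  Passing through~$\volj$ therefore
gives~\eqref{eq:main} with a constant of order~$n$.  It gives
Corollary~\ref{coro:ball} and Theorem~\ref{theo:fill} with~$\sqrt{n}$
in place of~$\log(n+1)$.  These are the best earlier bounds that we
know of.

\begin{remark}
Our proof follows the scheme of~\cite{BI95}.  One extends supporting
functionals of the stable norm to~$1$--Lipschitz functions, combines
them into a map to the stable torus, and bounds the Jacobian by a
trace.  In~\cite{BI95} the functionals come from a John decomposition
of the identity, and the trace is controlled by the {\em largest\/}
norm of a vector in an ellipsoid.  Here they are indexed by the whole
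sphere, and only the {\em mean\/} norm enters.

The convex geometry that we use is classical.  A mean frame is the
minimal mean width position of the dual ball, and Lemma~\ref{lem:iso}
is the isotropy condition of A.~Giannopoulos and V.~Milman~\cite{GM}.
The comparison with the usual volumes rests on Theorem~\ref{theo:pisier},
due to D.~Lewis, T.~Figiel, N.~Tomczak-Jaegermann and G.~Pisier.
\end{remark}

\section{Mean frames}
\label{sec:mean}

The function~$M$ is a norm on the space of linear maps~$\R^n \to E$.
Hence mean frames exist, are invertible, and satisfy~$M(A)=1$.  If~$A$
is a mean frame, so is~$AQ$ for every orthogonal matrix~$Q$.

The density of~$\volm$ is monotone in the norm and homogeneous of
degree~$n$.  It therefore depends continuously on the norm, and~$\volm$
is well defined on piecewise Finsler complexes.

In the following lemma, we identify~$E$ with~$\R^n$ through a mean
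frame, so that~$\volm$ is the Lebesgue measure.  By Rademacher's theorem
and homogeneity, the norm is differentiable at~$\sigma$--almost
every~$u \in S$.  We denote its differential by~$\xi_u$, and
set~$\xi_u=0$ at the remaining points.  The map~$u \mapsto \xi_u$ is
Borel, and each~$\xi_u$ has dual norm at most~$1$.

\begin{lemma}
\label{lem:iso}
Every~$v \in \R^n$ satisfies
\begin{equation}
\label{eq:iso}
n \int_S \xi_u(v) \, u \, d\sigma(u) = v.
\end{equation}
\end{lemma}

\begin{proof}
For an invertible matrix~$T$, the map~$T/M(T)$ satisfies the constraint
of Definition~\ref{def:mean}.  Since the identity is a mean frame, we
get
\[
M(T) \geq |\det T|^{1/n},
\]
with equality at~$T=I$.  Take~$T=I+tH$ for a matrix~$H$.  Both sides are
differentiable at~$t=0$, the left one by dominated convergence.  Their
derivatives must agree, that is,
\[
\int_S \xi_u(Hu) \, d\sigma(u) = \frac{1}{n} \, \tr \, H.
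\]
With~$Hu = \langle e,u \rangle v$, this is the scalar product
of~\eqref{eq:iso} with an arbitrary vector~$e$.
\end{proof}

Let~$K(E)$ be the {\em $K$--convexity constant\/} of~$E$.  This is the
norm of the projection of the Gaussian space~$L^2(E)$ onto the linear
functions.  We will use the following result, proved in \cite{Le, FT,
Pi82}; see also \cite[Chapters~2 and~3]{Pi89}.

\begin{theorem}
\label{theo:pisier}
Every~$n$--dimensional normed space~$E$ has linear coordinates in which
the norm and the dual norm satisfy
\[
\int_S \|u\| \, d\sigma(u) \cdot \int_S \|u\|_* \, d\sigma(u) \leq K(E).
\]
Moreover,~$K(E) \leq C \log(n+1)$ for a universal constant~$C$.
\end{theorem}

This is the constant~$C$ appearing in all our statements.

\begin{proposition}
\label{prop:vols}
On every~$n$--dimensional normed space~$E$, we have
\[
\volht \leq \volbh \leq \volm \leq K(E)^n \, \volht.
\]
\end{proposition}

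\begin{proof}
The first inequality is the Blaschke--Santal\'o
inequality~$|B|\,|B^*| \leq \omega_n^2$.  In any linear coordinates,
polar integration and Jensen's inequality give
\begin{equation}
\label{eq:polar}
\frac{|B|}{\omega_n} = \int_S \|u\|^{-n} \, d\sigma \geq
\left( \int_S \|u\| \, d\sigma \right)^{-n}.
\end{equation}
In the coordinates of a mean frame, this reads~$|B| \geq \omega_n$,
which is the second inequality.

For the third, take the coordinates of Theorem~\ref{theo:pisier},
rescaled so that~$\int_S \|u\| \, d\sigma = 1$.  The identity then
satisfies the constraint of Definition~\ref{def:mean}, so the density
of~$\volm$ is at most~$1$.  Applying~\eqref{eq:polar} to the dual norm,
we see that the density~$|B^*|/\omega_n$ of~$\volht$ is at
least~$K(E)^{-n}$.
\end{proof}

The John ellipsoid also satisfies the constraint of
Definition~\ref{def:mean}, so~$\volm \leq \volj$.  For Euclidean norms
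we have~$\volht=\volj$, and all these volumes coincide.

\section{Averaging Lipschitz functions}

The next proposition is the main step.  The map it produces need not
be~$1$--Lipschitz, but it does not increase the mean volume.

\begin{proposition}
\label{prop:average}
Let~$Y$ be a connected, locally finite, piecewise Finsler~$n$--complex.
Let~$(f_u)_{u \in S}$ be a family of~$1$--Lipschitz functions on~$Y$,
such that~$u \mapsto f_u(y)$ is a bounded Borel function for
each~$y \in Y$.  Then the map
\begin{equation}
\label{eq:F}
F \co Y \to \R^n, \qquad F(y) = n \int_S f_u(y) \, u \, d\sigma(u),
\end{equation}
is Lipschitz, and~$|F(Z)| \leq \volm(Z)$ for every Borel
set~$Z \subset Y$.
\end{proposition}

\begin{proof}
The map~$F$ is~$n$--Lipschitz for the Euclidean norm.  In particular,
the image of the~$(n-1)$--skeleton is a null set.

The function~$(u,y) \mapsto f_u(y)$ is Borel in~$u$ and continuous
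in~$y$, hence jointly Borel.  By the theorems of Rademacher and Fubini,
almost every point~$y$ of an open~$n$--simplex has the following
property: the function~$f_u$ is differentiable at~$y$ for almost
every~$u$.  Fix such a point.  We have~$|df_u(v)| \leq \|v\|_y$
for~$v \in T_yY$.  By dominated convergence,~$F$ is differentiable
at~$y$, and
\[
dF(v) = n \int_S df_u(v) \, u \, d\sigma(u).
\]

Let~$A$ be a mean frame of~$T_yY$.  Write~$dF \circ A = PQ$, where~$P$
is symmetric positive semidefinite and~$Q$ is orthogonal.
Since~$AQ^{-1}$ is again a mean frame, we may assume
that~$dF \circ A = P$.  Denoting by~$(e_i)$ the standard basis, we
compute
\begin{align*}
\tr \, P
&= n \int_S \sum_{i=1}^n df_u(Ae_i) \, \langle u,e_i \rangle \,
d\sigma(u) \\
&= n \int_S df_u(Au) \, d\sigma(u)
\; \leq \; n \int_S \|Au\|_y \, d\sigma(u) = n.
\end{align*}
The inequality of arithmetic and geometric means gives~$\det P \leq 1$.

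By definition,~$A$ carries the Lebesgue measure to~$\volm$.
Thus~$\det P$ is the Jacobian of~$F$ at~$y$ with respect to the mean
volume, and the area formula completes the proof.
\end{proof}

\begin{remark}
The rotation invariance of~$\sigma$ is what allows us to replace~$A$
by~$AQ^{-1}$.  A finitely supported measure, such as a John
decomposition, could be rotated onto the directions where the tangent
norm is largest.
\end{remark}

\section{Comparison with the stable torus}

We now prove Theorem~\ref{theo:comp}.  We first need the topological
consequence of essentialness.

\begin{lemma}
\label{lem:onto}
If~$X$ is~$\phi$--essential, every map~$X \to V/\Lambda$
inducing~$\phi$ is surjective.
\end{lemma}

\begin{proof}
A punctured~$n$--torus deformation retracts onto a complex of
dimension~$n-1$.  A nonsurjective map therefore factors, up to homotopy,
through such a complex.  Compose it with the
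covering~$V/\Lambda \to T^n$.  By cellular approximation, the composite
can be homotoped into the~$(n-1)$--skeleton of~$T^n$, which is excluded.
\end{proof}

Fix~$x_0 \in \overline{X}$.  The following extension of a linear
functional is standard, \cf~\cite{BI95}.

\begin{lemma}
\label{lem:extend}
Let~$\xi \in V^*$ have dual stable norm at most~$1$.  Then
\[
f^\xi(x) = \sup_{\gamma \in \Lambda} \,
\bigl( \xi(\gamma) - d(x,\gamma \cdot x_0) \bigr)
\]
is a~$1$--Lipschitz function on~$\overline{X}$.  It vanishes at~$x_0$
and satisfies
\begin{equation}
\label{eq:equiv}
f^\xi(\gamma \cdot x) = f^\xi(x) + \xi(\gamma),
\qquad \gamma \in \Lambda.
\end{equation}
For each~$x$, the value~$f^\xi(x)$ is a bounded Borel function
of~$\xi$.
\end{lemma}

\begin{proof}
The triangle inequality gives
\begin{equation}
\label{eq:lower}
\|\gamma\|_{\st} \leq d(x,\gamma \cdot x),
\qquad x \in \overline{X},\ \gamma \in \Lambda.
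\end{equation}
At~$x=x_0$, all the terms of the supremum are therefore nonpositive,
and the term with~$\gamma=0$ vanishes.  Hence~$f^\xi(x_0)=0$.  Being a
supremum of~$1$--Lipschitz functions which is finite at one
point,~$f^\xi$ is~$1$--Lipschitz, and~$|f^\xi(x)| \leq d(x,x_0)$.
Shifting the index in the supremum gives~\eqref{eq:equiv}.
Finally,~$f^\xi(x)$ is a countable supremum of continuous functions
of~$\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:comp}]
Identify~$(V,\|\cdot\|_{\st})$ with~$\R^n$ through a mean frame, and
let~$\xi_u$ be the functionals of Lemma~\ref{lem:iso}.
Define~$F \co \overline{X} \to \R^n$ by~\eqref{eq:F},
with~$f_u = f^{\xi_u}$.  By~\eqref{eq:equiv} and~\eqref{eq:iso}, we have
\[
F(\gamma \cdot x) - F(x) =
n \int_S \xi_u(\gamma) \, u \, d\sigma(u) = \gamma.
\]
Thus~$F$ descends to a map~$X \to V/\Lambda$ inducing~$\phi$, which is
surjective by Lemma~\ref{lem:onto}.

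Let~$Z \subset \overline{X}$ consist of one lift of each open simplex
of~$X$.  The~$\Lambda$--translates of~$F(Z)$ cover~$\R^n$.
Proposition~\ref{prop:average} now gives
\[
\volm(T(X,\phi)) \leq |F(Z)| \leq \volm(Z) = \volm(X).
\]
A flat Finsler torus is its own stable torus, which gives the cases of
equality claimed.
\end{proof}

\section{Proof of the stable systolic inequality}

Let~$K(X)$ be the supremum of the~$K$--convexity constants of the
tangent spaces to the~$n$--simplices of~$X$.
Let~$\lambda_1 \leq \dots \leq \lambda_n$ be the successive minima
of~$\Lambda$ for the stable norm, so that~$\lambda_1 = \stsys(X,\phi)$.

Since~$K(X) \leq C \log(n+1)$ and~$\volht \leq \volbh$,
Theorem~\ref{theo:main} is contained in the following result.

\begin{proposition}
\label{prop:K}
Every~$\phi$--essential piecewise Finsler~$n$--complex~$X$ satisfies
\[
\lambda_1 \cdots \lambda_n \leq \frac{2^n}{\omega_n} \, \volm(X)
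\leq \bigl( \sqrt{n} \, K(X) \bigr)^n \, \volht(X).
\]
\end{proposition}

\begin{proof}
Minkowski's second theorem states that
\[
\lambda_1 \cdots \lambda_n \leq \frac{2^n}{\omega_n} \,
\volbh(T(X,\phi)).
\]
By Proposition~\ref{prop:vols} and Theorem~\ref{theo:comp}, we have
\[
\volbh(T(X,\phi)) \leq \volm(T(X,\phi)) \leq \volm(X)
\leq K(X)^n \, \volht(X).
\]
The ball~$B^n$ contains a cube of side~$2/\sqrt{n}$, and
therefore~$2^n/\omega_n \leq n^{n/2}$.
\end{proof}

The bound has the optimal order~$\sqrt{n}$ whenever~$K(X)$ is bounded
independently of~$n$.  This is the case if the tangent norms embed
isometrically in a fixed space~$L^p$ with~$1<p<\infty$, or in any fixed
uniformly convex Banach space~\cite{Pi82}.

For the cube, where the inscribed Riemannian volume is least efficient,
we obtain an explicit combinatorial bound.  Comparison with a Riemannian
metric would give a constant of order~$\sqrt{n}$ here.

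\begin{corollary}
Let~$X$ be a~$\phi$--essential cubical~$n$--complex with~$N$ cubes of
dimension~$n$.  Give each cube the metric of the unit cube
of~$\ell^\infty$.  Then
\[
\stsys(X,\phi) \leq 2 \sqrt{\log 2n} \; N^{1/n}.
\]
\end{corollary}

\begin{proof}
Set~$m=\int_S \|u\|_\infty \, d\sigma$.  The map~$I/m$ satisfies the
constraint of Definition~\ref{def:mean}, so each cube has mean volume at
most~$m^n$.  A standard Gaussian vector~$g$ in~$\R^n$
satisfies~${\mathbb E}\|g\|_\infty \leq \sqrt{2 \log 2n}$
and~${\mathbb E}|g| \geq \sqrt{n/2}$.  Hence
\[
m = \frac{{\mathbb E}\|g\|_\infty}{{\mathbb E}|g|}
\leq \frac{2\sqrt{\log 2n}}{\sqrt{n}}.
\]
The first inequality of Proposition~\ref{prop:K}, applied to a
simplicial subdivision, gives~$\lambda_1 \leq \sqrt{n} \, m \, N^{1/n}$.
\end{proof}

We next return to the relative systole.  Let~$X_k$ be the cover of~$X$
of degree~$k^n$ corresponding to the subgroup~$\phi^{-1}(k\Lambda)$, and
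let~$\phi_k$ be the restriction of~$\phi$ to this subgroup.

\begin{corollary}
\label{coro:cover}
If~$X$ is~$\phi$--essential, then
\[
\lim_{k \to \infty} \frac{\sys(X_k,\phi_k)}{\volht(X_k)^{1/n}}
\leq C \sqrt{n} \, \log(n+1).
\]
\end{corollary}

\begin{proof}
The numerator is the minimum of~$d(x,(k\gamma) \cdot x)$ over
all~$x \in \overline{X}$ and nonzero~$\gamma \in \Lambda$.  It is at
least~$k\lambda_1$ by~\eqref{eq:lower}.  It is at
most~$k\lambda_1+o(k)$, as one sees by fixing~$x$ and an
element~$\gamma$ of stable norm~$\lambda_1$.  The denominator
equals~$k \, \volht(X)^{1/n}$, so the claim follows from
Theorem~\ref{theo:main}.
\end{proof}

\section{Volume of balls and fillings}
\label{sec:ball}

\begin{proof}[Proof of Corollary~\ref{coro:ball}]
We keep the coordinates on~$V$ and the bounded fundamental set~$Z$ from
the proof of Theorem~\ref{theo:comp}.  Let~$B_{\st}$ be the unit ball of
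the stable norm.  By~\eqref{eq:polar}, we
have~$|B_{\st}| \geq \omega_n$.

The ratio~$d(x,\gamma \cdot x)/\|\gamma\|_{\st}$ tends to~$1$
as~$\gamma$ tends to infinity in~$\Lambda$, \cf~\cite[\S 8.5]{BBI}.
Fix~$\varepsilon \in (0,1)$.  For~$r$ large enough, the ball~$B(x,r)$
thus contains all the translates~$\gamma \cdot Z$
with~$\|\gamma\|_{\st} \leq (1-\varepsilon) r$.  These translates are
disjoint, and their number is asymptotic to
\[
\frac{(1-\varepsilon)^n r^n \, |B_{\st}|}{\volm(T(X,\phi))}.
\]
Each of them has mean volume~$\volm(X) \geq \volm(T(X,\phi))$.
Letting~$\varepsilon$ tend to zero gives the first bound, which is an
equality for flat Riemannian tori.  The remaining bounds follow from
Proposition~\ref{prop:vols}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:fill}]
Identify the normed space with~$\R^n$ through a mean frame, and set
\[
f_u(x) = \max_{y \in \partial D} \,
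\bigl( \xi_u(y) - d_W(x,y) \bigr), \qquad x \in W.
\]
These functions satisfy the hypotheses of
Proposition~\ref{prop:average}, applied to a smooth triangulation
of~$W$.  For~$x,y \in \partial D$, we have
\[
\xi_u(y)-\xi_u(x) \leq \|x-y\| \leq d_W(x,y).
\]
Hence~$f_u=\xi_u$ on~$\partial D$.  By Lemma~\ref{lem:iso}, the map~$F$
defined by~\eqref{eq:F} restricts to the identity of~$\partial D$.

It follows that~$F$ has degree~$1$ modulo~$2$ over every interior point
of~$D$, so that~$D \subset F(W)$.  Proposition~\ref{prop:average} gives
\[
\volm(D) = |D| \leq |F(W)| \leq \volm(W).
\]
Combining this with Proposition~\ref{prop:vols}, we obtain
\[
\volbh(D) \leq \volm(D) \leq \volm(W) \leq
(C \log(n+1))^n \, \volht(W),
\]
which is the second inequality of the theorem.
\end{proof}

\begin{thebibliography}{KKSSW}

\bibitem[ABT]{ABT}
J.-C. \'Alvarez Paiva, F. Balacheff and K. Tzanev,
Isosystolic inequalities for optical hypersurfaces,
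{\em Adv. Math.} 301 (2016), 934--972.

\bibitem[BBI]{BBI}
D. Burago, Yu. Burago and S. Ivanov,
{\em A course in metric geometry},
Graduate Studies in Mathematics 33, Amer. Math. Soc., 2001.

\bibitem[BI95]{BI95}
D. Burago and S. Ivanov,
On asymptotic volume of tori,
{\em Geom. Funct. Anal.} 5 (1995), 800--808.

\bibitem[BI02]{BI02}
D. Burago and S. Ivanov,
On asymptotic volume of Finsler tori, minimal surfaces in normed
spaces, and symplectic filling volume,
{\em Ann. of Math.} 156 (2002), 891--914.

\bibitem[BI12]{BI12}
D. Burago and S. Ivanov,
Minimality of planes in normed spaces,
{\em Geom. Funct. Anal.} 22 (2012), 627--638.

\bibitem[FT]{FT}
T. Figiel and N. Tomczak-Jaegermann,
Projections onto Hilbertian subspaces of Banach spaces,
{\em Israel J. Math.} 33 (1979), 155--171.

\bibitem[GM]{GM}
A. Giannopoulos and V. Milman,
Extremal problems and isotropic positions of convex bodies,
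{\em Israel J. Math.} 117 (2000), 29--60.

\bibitem[Gr83]{Gr83}
M. Gromov,
Filling Riemannian manifolds,
{\em J. Differential Geom.} 18 (1983), 1--147.

\bibitem[Gr99]{Gr99}
M. Gromov,
{\em Metric structures for Riemannian and non-Riemannian spaces},
Progress in Mathematics 152, Birkh\"auser, 1999.

\bibitem[IMV]{IMV}
T. Ikonen, D. Marti and N. Vikman,
Systolic inequalities for metric surfaces via filling minimality,
arXiv:2607.22290.

\bibitem[Iv]{Iv}
S. Ivanov,
Volumes and areas of Lipschitz metrics,
{\em St. Petersburg Math. J.} 20 (2009), 381--405.

\bibitem[IK]{IK}
S. Ivanov and M. Katz,
Generalized degree and optimal Loewner-type inequalities,
{\em Israel J. Math.} 141 (2004), 221--233.

\bibitem[KKSSW]{KKSSW}
K. Katz, M. Katz, S. Sabourau, S. Shnider and S. Weinberger,
Relative systoles of relative-essential $2$--complexes,
{\em Algebr. Geom. Topol.} 11 (2011), 197--217.

\bibitem[Le]{Le}
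D. R. Lewis,
Ellipsoids defined by Banach ideal norms,
{\em Mathematika} 26 (1979), 18--29.

\bibitem[Na]{Na}
A. Nabutovsky,
Linear bounds for constants in Gromov's systolic inequality and related
results,
{\em Geom. Topol.} 26 (2022), 3123--3142.

\bibitem[Pa]{Pa}
P. Papasoglu,
Uryson width and volume,
{\em Geom. Funct. Anal.} 30 (2020), 574--587.

\bibitem[Pi82]{Pi82}
G. Pisier,
Holomorphic semigroups and the geometry of Banach spaces,
{\em Ann. of Math.} 115 (1982), 375--392.

\bibitem[Pi89]{Pi89}
G. Pisier,
{\em The volume of convex bodies and Banach space geometry},
Cambridge Tracts in Mathematics 94, Cambridge Univ. Press, 1989.

\bibitem[Sa]{Sa}
S. Sabourau,
Local extremality of the Calabi--Croke sphere for the length of the
shortest closed geodesic,
{\em J. London Math. Soc.} 82 (2010), 549--562.

\end{thebibliography}

\end{document}
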